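# Phantoms on flag varieties and toric Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** A proper complex dg category with a full exceptional collection embeds in the derived category of a flag variety, or of a toric Fano variety, if and only if it is defined over $\overline{\mathbb Q}$. We prove this and show that sufficiently large complete flag varieties, symplectic Grassmannians and powers of the Hirzebruch surface $\mathbb F_1$ contain phantoms. They also carry non-full exceptional collections of maximal length. Their full exceptional collections form infinitely many braid group orbits, even modulo autoequivalences. Thus Kuznetsov's fullness conjecture and the Bondal–Polishchuk conjecture both fail for homogeneous varieties, including some of Picard rank one, and for toric Fano varieties.

## 1. Introduction

Let $X$ be a smooth complex projective variety with a full exceptional collection. A *phantom* on $X$ is a nonzero admissible subcategory of $D^b(X)$ with vanishing Grothendieck group and Hochschild homology. Kuznetsov conjectured that every exceptional collection of length $\operatorname{rk}K_0(X)$ is full [Ku, Conj. 1.10]. Bondal and Polishchuk conjectured that any two full exceptional collections are related by mutations and shifts [BP, Conj. 2.2].

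### Previous results

The first phantoms were found on varieties of general type [GO, BBKS]. Orlov embedded every proper dg category with a full exceptional collection in the derived category of a tower of projective bundles built from that category [Or2]. Efimov showed that such categories can contain phantoms [Ef]. Krah disproved Kuznetsov's conjecture on the blow-up of $\mathbb P^2$ in ten general points [Kr]. Further phantoms are known on rational surfaces [K+, MXY] and on dg quivers with three vertices [LS]. There are none on del Pezzo surfaces [Pi], nor on surfaces with a smooth anticanonical divisor [BK, MXY].

The Bondal–Polishchuk conjecture holds for del Pezzo surfaces (Kuleshov–Orlov) and for Fano threefolds of Picard rank one (Nordskova–Van den Bergh); see the introduction of [No]. Chang, Haiden and Schroll disproved it for certain Fukaya categories [CHS]. Nordskova [No], and then Ouchi and Yoshida [OY], disproved it for certain weak Fano threefolds. In these geometric counterexamples the inequivalent collections differ by spherical twists, so they become equivalent modulo autoequivalences.

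To my knowledge, both conjectures and the existence of phantoms remained open for rational homogeneous varieties and for toric varieties, the two basic classes of varieties with full exceptional collections.

### Results

For $m\ge1$, say that $X$ has *size $m$* if it is one of the following.

* **(a)** The variety of complete flags in $\mathbb C^n$, with $n\ge 2m+1$.
* **(b)** The toric Fano variety $(\mathbb F_1)^n$, with $n\ge m$, where $\mathbb F_1$ is the blow-up of $\mathbb P^2$ in a point.
* **(c)** The Grassmannian of isotropic $k$-planes in a symplectic space of dimension $n$, with $k\ge 2m$ and $n>2(m+1)k$.
* **(d)** An orthogonal Grassmannian with $k,n$ satisfying the same inequalities, or $G/B$ where the Dynkin diagram of $G$ has a subdiagram $A_{2m}$.

**Theorem A.** *There is an integer $m$ such that the following hold.*

1. *Every variety of size $m$ contains a phantom.*
2. *In cases (a)–(c), $X$ has an exceptional collection of length $\operatorname{rk}K_0(X)$ that is not full.*
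3. *In cases (a)–(c), the full exceptional collections on $X$ form infinitely many orbits under mutations, shifts and all autoequivalences of $D^b(X)$.*

**Theorem B.** *Let $\mathcal T$ be a proper pretriangulated dg category over $\mathbb C$ with a full exceptional collection. The following are equivalent.*

1. *$\mathcal T$ is defined over $\overline{\mathbb Q}$.*
2. *For some $m$, $\mathcal T$ embeds fully faithfully in $D^b(X)$ for every $X$ of size $m$.*
3. *$\mathcal T$ embeds fully faithfully in $D^b(X)$ for some rational homogeneous or smooth projective toric variety $X$.*

Parts 2 and 3 of Theorem A in case (c) use the fullness theorem of Guseva and Novikov [GN]. Nothing else depends on it. I do not estimate $m$. The three questions are not decided here for projective spaces or ordinary Grassmannians, and §9 shows why the method cannot apply to them.

### Method

Part of the method resembles the viewpoint of Ricolfi [Ri]: Atiyah classes are morphisms of the equivariant derived category, and for a reductive group the equivariant morphisms are exactly the invariant ones. We look for equivariant objects between which *all* morphisms are invariant.

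On $G/B$ we find $2^m$ objects whose only morphisms are products of relative Atiyah classes, and these form a commutative cube (§5). On isotropic Grassmannians we find the same cube by lifting to equivariant modules and using reductivity (§6). On the other hand, the rational Hurewicz theorem shows that commutative cubes contain every exceptional collection defined over $\mathbb Q$ (§3).

For Theorem A(3) we use spherical twists and field automorphisms to separate braid orbits. That idea comes from [No, OY], following a principle of [CHS]. The additional ingredient is a single threefold whose spherical objects have unbounded fields of definition (§7).

## 2. Conventions

A *category* is a proper, pretriangulated, idempotent complete dg category over a field $\Bbbk\subset\mathbb C$. Functors are quasi-functors, and an *embedding* is a fully faithful functor. A collection $(E_1,\dots,E_r)$ is exceptional if $\operatorname{RHom}(E_i,E_i)=\Bbbk$ and $\operatorname{RHom}(E_j,E_i)=0$ for $j>i$. It generates an admissible subcategory.

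An embedding $\mathcal T\to\mathcal T'$ is *complemented* if its image is generated by a subcollection of a full exceptional collection of $\mathcal T'$. Mutating the other members to the right gives
$$\mathcal T'=\langle\mathcal T,F_1,\dots,F_s\rangle$$
with the $F_i$ exceptional. Hence every full exceptional collection of $\mathcal T$ extends to one of $\mathcal T'$. Complemented embeddings are therefore closed under composition. They are also preserved by extension of scalars.

We use gluing of dg categories [KL, §4], [Or2, §3]. A functor $\Phi:\mathcal C\to\mathcal T$ determines, up to equivalence, a category $\langle\mathcal T,\mathcal C\rangle$ with $\operatorname{RHom}(C,T)=0$ and gluing bimodule $\operatorname{RHom}(T,C)=\operatorname{RHom}_{\mathcal T}(T,\Phi C)$. When $\mathcal C$ is generated by one exceptional object with image $M$, we write $\mathcal T\{M\}$ for this category. Shifting $M$ does not change it. An embedding $\iota:\mathcal T\to\mathcal T'$ induces an embedding $\mathcal T\{M\}\to\mathcal T'\{\iota M\}$, which is complemented if $\iota$ is.

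For a finite poset $P$, let $D(P)$ be the bounded derived category of contravariant functors from $P$ to finite-dimensional vector spaces. Let $h_p$ be the projective with $h_p(q)=\Bbbk$ for $q\le p$ and $h_p(q)=0$ otherwise. Then $\operatorname{RHom}(h_p,M)=M(p)$, and the $h_p$ form a full exceptional collection.

Let $2^{[m]}$ be the poset of subsets of $[m]=\{1,\dots,m\}$. The map $p\mapsto\{q:q\le p\}$ identifies $P$ with an induced subposet of $2^{[|P|]}$. So there is a complemented embedding
$$D(P)\to D(2^{[m]})\qquad\text{for every } m\ge |P|. \tag{2.1}$$

An *$m$-cube* in a category is a family of objects $(E_S)_{S\subset[m]}$ such that

* $\operatorname{RHom}(E_S,E_T)$ is $\Bbbk$, in degree $0$, if $S\subset T$, and is zero otherwise;
* composites of nonzero morphisms between these objects are nonzero.

**Lemma 2.1.** *An $m$-cube generates a subcategory equivalent to $D(2^{[m]})$.*

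*Proof.* Choose nonzero maps $f_S:E_\emptyset\to E_S$. For $S\subset T$ there is a unique $f_{ST}:E_S\to E_T$ with $f_{ST}f_S=f_T$. Uniqueness gives $f_{TU}f_{ST}=f_{SU}$. Thus the cohomology of the dg endomorphism algebra of $\bigoplus E_S$ is the incidence algebra of $2^{[m]}$. It lies in degree zero, so the dg algebra is formal. ∎

**Lemma 2.2.** *Let $X$ be smooth and projective over $\overline{\mathbb Q}$. Every exceptional object of $D^b(X_{\mathbb C})$ is defined over $\overline{\mathbb Q}$, and its isomorphism class is fixed by $\operatorname{Aut}^0(X_{\mathbb C})$.*

*Proof.* Simple complexes without negative self-extensions have a moduli algebraic space, locally of finite type over $\overline{\mathbb Q}$, with tangent space $\operatorname{Ext}^1(E,E)$ at $E$ [In]. An exceptional object is an isolated point of its base change to $\mathbb C$. Both assertions follow. ∎

## 3. Cubes are universal over $\mathbb Q$

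In this section $\Bbbk=\mathbb Q$.

**Theorem 3.1.** *Every category over $\mathbb Q$ with a full exceptional collection has a complemented embedding in $D(2^{[m]})$ for all large $m$.*

A *$P$-complex* is a finite simplicial complex $K$ with nonempty subcomplexes $K_p$, for $p\in P$, such that $K_q\subset K_p$ whenever $p\le q$. We regard the empty simplex as a simplex of dimension $-1$ of each $K_p$. The augmented rational chain complexes $\widetilde C(K_p)$ form an object $\widetilde C(K)$ of $D(P)$.

**Lemma 3.2.** *Every $M\in D(P)$ is isomorphic to a shift of $\widetilde C(K)$ for some $P$-complex $K$.*

*Proof.* We use the rational Hurewicz theorem [KK]: if $Z$ is $(a-1)$-connected and $a\ge2$, then $\pi_d(Z)\otimes\mathbb Q\to \widetilde H_d(Z;\mathbb Q)$ is bijective for $1\le d\le 2a-2$.

Represent $M$ by a bounded complex of finite sums of the $h_p$. After a shift, it lies in homological degrees $[a,2a-1]$ for some $a\ge2$. Adding summands in order of increasing degree builds $M$ from $0$ by steps
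$$M'\rightsquigarrow M''=\operatorname{Cone}\big(z:h_p[d]\to M'\big),\qquad a-1\le d\le 2a-2.$$
We realise every stage by a $P$-complex in which all $K_q$ are $(a-1)$-connected. For $0$, take all $K_q$ to be one point.

Suppose $M'\cong\widetilde C(K)$. Then $z$ is an element of $\widetilde H_d(K_p;\mathbb Q)$. By rational Hurewicz and simplicial approximation, a nonzero multiple of $z$ is represented by a simplicial map $f:\Sigma\to K_p$ from a triangulated $d$-sphere.

Take the vertices of $\Sigma$ disjoint from those of $K$. Adjoin to $K_p$ all subsets of the sets $\sigma\cup f(\sigma)$, for $\sigma\in\Sigma$. The result deformation retracts to $K_p$ by the straight-line homotopy moving each vertex $v\in\Sigma$ to $f(v)$. Now adjoin a cone over $\Sigma$, with a new apex, and call the resulting complex $L$. Relative to $K_p$, it is homotopy equivalent to $K_p\cup_f e^{d+1}$. Every simplex of $L$ outside $K_p$ has a new vertex, so $L\cap K=K_p$.

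Put $K'=K\cup L$. Put $K'_q=K_q\cup L$ for $q\le p$, and $K'_q=K_q$ otherwise. This is a $P$-complex, and its members are $(a-1)$-connected because $d+1\ge a$. There is an exact sequence
$$0\to\widetilde C(K)\to\widetilde C(K')\to h_p\otimes C(L,K_p)\to0,$$
and $C(L,K_p)\simeq\mathbb Q[d+1]$. The connecting map $h_p[d]\to\widetilde C(K)$ is determined by its value at $p$, so it is a nonzero multiple of $z$. Hence $\widetilde C(K')\cong M''$. ∎

**Lemma 3.3.** *For every $M\in D(P)$ there are a finite poset $P'$ and a complemented embedding $D(P)\{M\}\to D(P')$.*

*Proof.* By Lemma 3.2 we may assume $M=\widetilde C(K)$. Let $P'$ be the disjoint union of $P$ and the set of simplices of $K$, including $\emptyset$. Keep the order on $P$, order the simplices by reverse inclusion, and declare $p<\sigma$ exactly when $\sigma\in K_p$. This is a partial order, because the $K_p$ are subcomplexes and decrease with $p$.

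Consider the complex of projectives
$$E=\Big[\cdots\to\bigoplus_{\dim\sigma=1}h_\sigma\to\bigoplus_{\dim\sigma=0}h_\sigma\to h_\emptyset\Big]$$
with the simplicial differential and with $h_\sigma$ in homological degree $\dim\sigma$. Its restriction to $P$ is $\widetilde C(K)$. Its value at a simplex $\tau$ is the augmented chain complex of $\tau$. Hence $\operatorname{RHom}(h_\tau,E)=0$ for $\tau\ne\emptyset$, and consequently
$$\operatorname{RHom}(E,E)=\operatorname{RHom}(h_\emptyset[-1],E)=\mathbb Q.$$
Also $\operatorname{RHom}(h_\sigma,h_p)=0$ for all simplices $\sigma$ and all $p\in P$, so $\operatorname{RHom}(E,h_p)=0$. Therefore
$$\big((h_p)_{p\in P},\ E,\ (h_\sigma)_{\sigma\neq\emptyset}\big)$$
is an exceptional collection, when each group is ordered compatibly with $P'$. It generates $h_\emptyset$, so it is full. The $h_p$ and $E$ generate $D(P)\{M\}$. ∎

*Proof of Theorem 3.1.* By (2.1) it suffices to find a complemented embedding in some $D(P)$. We induct on the length of the collection $(E_1,\dots,E_r)$, the case $r=1$ being clear. The subcategory $\mathcal T'=\langle E_1,\dots,E_{r-1}\rangle$ is admissible, so the whole category is $\mathcal T'\{M\}$ for some $M\in\mathcal T'$. Choose a complemented embedding $\iota:\mathcal T'\to D(P)$, and compose $\mathcal T'\{M\}\to D(P)\{\iota M\}$ with the embedding of Lemma 3.3. ∎

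## 4. Algebraic coefficients

**Theorem 4.1.** *Every category over $\overline{\mathbb Q}$ with a full exceptional collection embeds in $D(2^{[m]})$, taken over $\overline{\mathbb Q}$, for all large $m$.*

*Proof.* By the same induction, it suffices to embed $D(P)\{M\}$ for an object $M$ defined over $\overline{\mathbb Q}$.

After a shift, $M$ is a complex in cohomological degrees $0,\dots,r$, with $r\geq1$, whose terms are $M^i\otimes\overline{\mathbb Q}$ for finite sums $M^i$ of the rational projectives $h_p$. The matrix entries of its differential lie in a number field $\mathbb Q(\theta)$, which we may take of degree $d\ge2$.

Let $f(x,y)$ be the homogenised minimal polynomial of $\theta$, and let $R=\mathbb Q[x,y]/(f)$. Evaluation at $(\theta,1)$ is a bijection $R_j\to\mathbb Q(\theta)$ for $j\ge d-1$. Lift the matrix entries of the differential to $R_d$. Consecutive lifted matrices compose to zero, because evaluation is injective on $R_{2d}$.

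Let $\mathcal C$ be the bounded derived category of the abelian category of finite-dimensional graded $R$-modules concentrated in degrees $0,\dots,rd$. The truncated free modules $Q_j=R(-j)_{\le rd}$, for $0\le j\le rd$, are projective and form a full exceptional collection. The lifted matrices define a functor over $\mathbb Q$,
$$\Phi:\mathcal C\to D(P),\qquad \Phi(N)=\big[M^0\otimes N_0\to M^1\otimes N_d\to\cdots\to M^r\otimes N_{rd}\big].$$

Over $\overline{\mathbb Q}$, put $\ell=x-\theta y$ and $E=(R_{\overline{\mathbb Q}}/\ell)_{\le rd}$. Then $\Phi(E)\cong M$. Truncating the periodic resolution of $R_{\overline{\mathbb Q}}/\ell$ gives
$$0\to Q_{rd}\xrightarrow{f/\ell}Q_{(r-1)d+1}\xrightarrow{\ \ell\ }\cdots\to Q_d\xrightarrow{f/\ell}Q_1\xrightarrow{\ \ell\ }Q_0\to E\to0 .$$
So $\operatorname{RHom}(E,E)$ is a complex of one-dimensional spaces in degrees $0,\dots,2r$. Its differentials are alternately $0$ and multiplication by $f_x(\theta,1)\ne0$, beginning with $0$. Hence $E$ is exceptional.

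The gluing $\langle D(P),\mathcal C\rangle$ along $\Phi$ has a full exceptional collection over $\mathbb Q$. By Theorem 3.1 it embeds in some $D(2^{[m]})$. After extension of scalars it contains $\langle D(P),E\rangle=D(P)\{M\}$. ∎

## 5. Cubes on toric varieties and flag varieties

Give each variety of size $m$ its split model over $\mathbb Q$. This section and the next prove the following.

**Theorem 5.1.** *If $X$ has size $m$, there is an embedding $D(2^{[m]})\to D^b(X)$ defined over $\mathbb Q$. In cases (a)–(c) it is complemented over $\mathbb C$.*

### Powers of $\mathbb F_1$

Let $e$ be the exceptional curve of $\mathbb F_1$ and $H$ the pullback of a line. The collection $(\mathcal O,\mathcal O(e),\mathcal O(H),\mathcal O(2H))$ is full and exceptional, and $\operatorname{RHom}(\mathcal O,\mathcal O(e))=\mathbb Q$. Exterior products of its members form a full exceptional collection on $(\mathbb F_1)^n$. By the Künneth formula, the products involving only $\mathcal O$ and $\mathcal O(e)$ form an $n$-cube. Lemma 2.1 and (2.1) now give case (b).

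### The cube of Atiyah classes

Let $G$ be split, semisimple and simply connected. Let $\alpha_1,\dots,\alpha_{2m}$ be consecutive simple roots forming a subdiagram $A_{2m}$. Write $L(\lambda)$ for the line bundle on $G/B$ attached to a weight $\lambda$, normalised so that dominant weights give globally generated bundles. For a set $J$ of simple roots, let $P_J$ be the parabolic subgroup whose Levi factor has simple roots $J$.

For $i\in[m]$, let $\Omega_i=L(-\alpha_{2i-1})$. This is the relative cotangent bundle of the $\mathbb P^1$-fibration $G/B\to G/P_{\{\alpha_{2i-1}\}}$. The relative Atiyah class of the line bundle of the corresponding fundamental weight is an equivariant morphism
$$a_i:\mathcal O\to\Omega_i[1].$$

**Proposition 5.2.** *The objects $E_S=\big(\bigotimes_{i\in S}\Omega_i\big)[|S|]$ form an $m$-cube. For $S\subset T$, the space $\operatorname{Hom}(E_S,E_T)$ is spanned by $\prod_{i\in T\setminus S}a_i$.*

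*Proof.* We have $\operatorname{RHom}(E_S,E_T)=R\Gamma(L(\lambda))[|T|-|S|]$, where
$$\lambda=\sum_i\epsilon_i\alpha_{2i-1},\qquad \epsilon_i=1_S(i)-1_T(i).$$
Put $\epsilon_{m+1}=0$.

Suppose $S\not\subset T$, and let $i$ be the largest index with $\epsilon_i=1$. If $\epsilon_{i+1}=0$, then $\langle\lambda+\rho,\alpha_{2i}^\vee\rangle=0$. If $\epsilon_{i+1}=-1$, then $\lambda+\rho$ pairs to $1-1=0$ with the coroot $\alpha_{2i}^\vee+\alpha_{2i+1}^\vee$. In both cases $L(\lambda)$ is acyclic by Bott's theorem.

Suppose $S\subset T$, and put $U=T\setminus S$. Then $\lambda+\rho=w\rho$, where $w$ is the product of the commuting reflections in the roots $\alpha_{2i-1}$, $i\in U$. By Bott's theorem, the cohomology of $L(\lambda)$ is the trivial one-dimensional representation, in degree $|U|$.

It remains to show that $\prod_{i\in U}a_i\neq0$; this also gives the condition on composites. Restrict to a fibre $(\mathbb P^1)^U$ of $G/B\to G/P_{\{\alpha_{2i-1}:\,i\in U\}}$. By functoriality, $a_i$ restricts to the pullback from the $i$-th factor of the Atiyah class of $\mathcal O_{\mathbb P^1}(1)$. That class generates $H^1(\Omega_{\mathbb P^1})$. The product is nonzero by the Künneth formula. ∎

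This gives the embedding for every $G/B$ in (a) and (d).

For the complement in case (a), put $X_i=G/P_{\{\alpha_{2j}:\ i<j\le m\}}$, so that $X_m=G/B$. The bundle $\Omega_i$ descends to $X_i$, because $\alpha_{2i-1}$ is orthogonal to $\alpha_{2j}$ for $j>i$. It has degree one on the fibres of the $\mathbb P^1$-fibration $X_i\to X_{i-1}$. The projective bundle formula [Or1] gives
$$D^b(X_i)=\langle D^b(X_{i-1}),\ D^b(X_{i-1})\otimes\Omega_i\rangle .$$
The partial flag variety $X_0$ has Kapranov's full exceptional collection, which contains $\mathcal O$ [Ka]. Iterating the formula gives a full exceptional collection on $G/B$ containing a shift of every $E_S$.

## 6. Cubes on isotropic Grassmannians

Let $V$ be an $n$-dimensional rational vector space with a split nondegenerate alternating or symmetric form. Let $X\subset\operatorname{Gr}(k,V)$ be the isotropic Grassmannian, where $k\ge2m$ and $n>2(m+1)k$. Let $\mathcal U$ be the tautological subbundle. The filtration by a linear function on weights used below is in the spirit of Špenko and Van den Bergh [SV].

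### Step 1. An equivariant model

Put $W=\mathbb Q^k$ and $H=GL(W)$. Let $e_1,\dots,e_k$ be the weights of $W$. The *degree* of a weight $\mu\in\mathbb Z^k$ is $|\mu|=\sum\mu_i$. For dominant $\mu$, let $W_\mu$ be the irreducible representation and $\Sigma^\mu\mathcal U$ the associated bundle.

Let $N=\bigwedge^2W$ in the alternating case and $N=S^2W$ in the symmetric case. The equations of isotropy on $\operatorname{Hom}(W,V)$ give a map $N\to S^2(V^*\otimes W)$. Their Koszul complex is the $H$-equivariant graded-commutative dg algebra
$$A=\operatorname{Sym}(\mathfrak g),\qquad \mathfrak g=(V^*\otimes W)\oplus N[1].$$

Set
$$\chi=2m\,(k-1,k-2,\dots,0),\qquad \Lambda=\{\chi+\beta:\ \beta\in\mathbb Z_{\ge0}^k,\ |\beta|\le2m\}.$$
Every weight in $\Lambda$ is dominant and has entries between $0$ and $2mk$. Let $\mathcal A$ be the dg category formed by the equivariant modules $A\otimes W_\mu$ for $\mu\in\Lambda$. Thus
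$$\mathcal A(\mu,\nu)=\operatorname{Hom}_H(W_\mu,A\otimes W_\nu).$$

**Lemma 6.1.** *$\operatorname{Perf}(\mathcal A)$ is equivalent to $\langle\Sigma^\mu\mathcal U:\mu\in\Lambda\rangle\subset D^b(X)$.*

*Proof.* Let $\mathcal N$ be the bundle on $\operatorname{Gr}(k,V)$ associated with $N$. The Koszul complex $\bigwedge^\bullet\mathcal N$ resolves $\mathcal O_X$.

All entries of weights of $W_\mu^*\otimes\bigwedge^jN\otimes W_\nu$ are at most $k+1+2mk$, which is at most $n-k$. By Bott's theorem, $\Sigma^\lambda\mathcal U$ has no higher cohomology on $\operatorname{Gr}(k,V)$ if $\lambda_1\le n-k$. So $\operatorname{RHom}_X(\Sigma^\mu\mathcal U,\Sigma^\nu\mathcal U)$ is computed by the global sections of $(\Sigma^\mu\mathcal U)^*\otimes\bigwedge^\bullet\mathcal N\otimes\Sigma^\nu\mathcal U$.

The non-injective maps have codimension at least two in $\operatorname{Hom}(W,V)$, so this complex of sections is $\mathcal A(\mu,\nu)$. It lies in nonpositive cohomological degrees. Hence the higher Ext groups on $X$ vanish, and the natural dg functor from $\mathcal A$ to vector bundles on $X$ is a quasi-isomorphism on morphism complexes. ∎

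Write $h_\nu=\mathcal A(-,\nu)$ for the representable modules.

### Step 2. Modules from the Borel subgroup

Let $B\subset H$ be the Borel subgroup whose roots are negative. For a dominant weight $\nu$, let $W_\nu\to\mathbb Q_\nu$ be the $B$-equivariant projection onto the highest weight. Borel–Weil–Bott and Frobenius reciprocity give, for any $H$-module $R$,
$$\operatorname{Ext}^i_B(W_\mu,R\otimes\mathbb Q_\nu)=\operatorname{Ext}^i_H(W_\mu,R\otimes W_\nu). \tag{6.1}$$
This vanishes for $i>0$ because $H$ is reductive.

Consider finitely generated $B$-equivariant dg $A$-modules $M$ whose weights lie in $\chi+\mathbb Z^k_{\ge0}$. Each defines a right dg $\mathcal A$-module
$$\Psi(M)(\mu)=\operatorname{Hom}_{A,B}(A\otimes W_\mu,M)=\operatorname{Hom}_B(W_\mu,M).$$
Only the summand of $M$ of degree $|\mu|$ contributes. Its weights lie in $\Lambda$ and so are dominant. By (6.1), $\Psi$ is exact, and in each cohomological degree $\Psi(M)(\mu)$ has the same dimension as the weight space $M_\mu$.

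The highest weight vector generates $W_\mu$ as a $B$-module. Evaluation on it is therefore injective, and hence is an isomorphism of complexes
$$\Psi(M)(\mu)\cong M_\mu. \tag{6.2}$$
Formula (6.1) also gives $\Psi(A\otimes\mathbb Q_\nu)=h_\nu$ for $\nu\in\Lambda$.

### Step 3. A new exceptional collection

Define $c(\mu)=\sum c_a\mu_a$, where
$$(c_1,\dots,c_k)=(k-m,\dots,2,1,-1,-2,\dots,-m).$$
Let $\mathfrak g_-\subset\mathfrak g$ be the span of the weight vectors with $c<0$. It is $B$-stable because the $c_a$ decrease. Let $I\subset A$ be the ideal it generates. The differential preserves weights, and every monomial with $c<0$ lies in $I$. So $I$ is a dg ideal. Put $\bar A=A/I$.

The weights of $\mathfrak g$ with $c=0$ are exactly
$$\gamma_i=e_{k-m+1-i}+e_{k-m+i},\qquad i\in[m].$$
They are linearly independent, and each is the weight of a single odd generator $\xi_i\in N[1]$. All weights of $\bar A$ have $c\ge0$. The part of $\bar A$ with $c=0$ is the exterior algebra on $\xi_1,\dots,\xi_m$, with zero differential. Each $\xi_i$ is a $B$-eigenvector in $\bar A$, since lowering its weight makes $c$ negative.

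For $\nu\in\Lambda$, put $Z_\nu=\Psi(\bar A\otimes\mathbb Q_\nu)$.

**Lemma 6.2.** *The $Z_\nu$ lie in $\operatorname{Perf}(\mathcal A)$ and generate it. If $c(\mu)\le c(\nu)$, composition with $h_\mu\to Z_\mu$ gives*
$$\operatorname{RHom}(Z_\mu,Z_\nu)\cong\bar A_{\mu-\nu}. \tag{6.3}$$

*Proof.* As equivariant graded modules, $I^j/I^{j+1}=\bar A\otimes\operatorname{Sym}^j\mathfrak g_-$. The differential is $d_{\bar A}\otimes1$ plus terms that lower the number of odd factors in $\operatorname{Sym}^j\mathfrak g_-$. Filter by that number, and refine by composition series of $B$-modules. For $j\geq1$, the resulting quotients are shifts of modules $\bar A\otimes\mathbb Q_\beta$ with $\beta\in\mathbb Z_{\ge0}^k$ and $c(\beta)<0$.

For degree reasons, $\Psi$ kills $I^j\otimes\mathbb Q_\nu$ when $j>2m$, and kills $\bar A\otimes\mathbb Q_{\nu+\beta}$ when $\nu+\beta\notin\Lambda$. So the kernel of the surjection $h_\nu\to Z_\nu$ has a finite filtration by shifts of modules $Z_\lambda$ with $\lambda\in\Lambda$ and $c(\lambda)<c(\nu)$.

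Induction on $c(\nu)$ now shows that the $Z_\nu$ are perfect and generate, and that this kernel lies in $\langle h_\lambda:c(\lambda)<c(\nu)\rangle$. By (6.2), $\operatorname{RHom}(h_\lambda,Z_\nu)=\bar A_{\lambda-\nu}$, which is zero when $c(\lambda)<c(\nu)$. So if $c(\mu)\le c(\nu)$, the functor $\operatorname{RHom}(-,Z_\nu)$ kills the kernel of $h_\mu\to Z_\mu$. This gives (6.3). ∎

Order $\Lambda$ by decreasing $c$, and then by decreasing degree. By (6.3), the $Z_\nu$ form a full exceptional collection of $\operatorname{Perf}(\mathcal A)$.

For $S\subset[m]$, put
$$\nu(S)=\chi+\sum_{i\notin S}\gamma_i\in\Lambda,\qquad E_S=Z_{\nu(S)}[m-|S|].$$
All $\nu(S)$ have the same value of $c$. By (6.3), $\operatorname{RHom}(E_S,E_T)$ is $\mathbb Q$ in degree zero if $S\subset T$, and is zero otherwise. Its generator is induced by multiplication by $\prod_{i\in T\setminus S}\xi_i$, which is a map of $B$-equivariant dg modules. Composites of generators are therefore generators, up to sign. So the $E_S$ form an $m$-cube, and we obtain a complemented embedding $D(2^{[m]})\to\operatorname{Perf}(\mathcal A)$. Lemma 6.1 gives the embedding in $D^b(X)$.

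### Step 4. The complement in the symplectic case

Kuznetsov and Polishchuk [KP, §9] constructed an exceptional collection on the symplectic Grassmannian that contains all bundles $\Sigma^\lambda\mathcal U^*$ with
$$n-k\ge\lambda_1\ge\dots\ge\lambda_k\ge k.$$
Guseva and Novikov proved that this collection is full [GN]. Dualising and twisting by a line bundle gives a full exceptional collection containing all $\Sigma^\mu\mathcal U$ with $n-2k\ge\mu_1\ge\dots\ge\mu_k\ge0$. These include all $\mu\in\Lambda$. Hence $\operatorname{Perf}(\mathcal A)\to D^b(X)$ is complemented over $\mathbb C$. This finishes the proof of Theorem 5.1. ∎

## 7. Exceptional collections with many conjugates

For a variety $Y$ over $\mathbb Q$, the group $\operatorname{Aut}(\mathbb C)$ acts on the isomorphism classes of objects of $D^b(Y_{\mathbb C})$. We call the translates of an object its *conjugates*.

**Proposition 7.1.** *There is a smooth projective threefold $Y$ with a full exceptional collection over $\mathbb Q$ such that, for every $j\ge2$, some full exceptional collection on $Y_{\mathbb C}$ has a member with at least $j$ conjugates.*

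*Proof.* **The threefold.** Let $D\subset\mathbb P^2$ be the nodal cubic with normalisation $\nu(t)=[t:t^2:t^3-1]$. Its node is $\nu(0)=\nu(\infty)$. Identify $\operatorname{Pic}^0(D)$ with $\mathbb G_m$ by sending a degree zero divisor $\sum a_i\nu(s_i)$ to $\prod s_i^{a_i}$. The parameters of three collinear smooth points have product $1$.

Let $u_1=2,u_2=3,\dots,u_8=19$ be the first eight primes, and let $u$ be their product. Let $S$ be the blow-up of $\mathbb P^2$ at the points $\nu(u_i)$. Let $Y$ be the blow-up of $S\times\mathbb P^1$ along the graph of the lifted map $\nu:\mathbb P^1\to S$. By [Or1], $Y$ has a full exceptional collection over $\mathbb Q$ containing $\mathcal O_Y$.

The map $Y\to\mathbb P^1$ is smooth. For $t\ne0,\infty,u_1,\dots,u_8$, the fibre $Y_t$ is the blow-up of $\mathbb P^2$ at nine distinct smooth points of $D$. Over this open set the strict transforms of $D$ form a constant family of anticanonical curves. Their class is $\delta=3H-\sum_{i=1}^9e_i$, where $H$ is the class of a line and the $e_i$ are the exceptional curves. We have $\delta^2=0$. Restriction to $D$ gives a homomorphism
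$$\wp_t:\delta^\perp\to\mathbb C^*,\qquad dH+\sum a_ie_i\mapsto u_1^{a_1}\cdots u_8^{a_8}\,t^{a_9}.$$

Fix $j\ge2$ and put $\beta=e_1-e_2+j\delta$. Then
$$\beta^2=-2,\qquad \beta\cdot\delta=0,\qquad \wp_t(\beta)=\tfrac23(ut)^{-j}.$$
Choose $t_j\in\mathbb C$ with $3(ut_j)^j=2$. It has degree $j$ over $\mathbb Q$ by Eisenstein's criterion. Put $\Sigma=Y_{t_j}$.

The lattice $\delta^\perp$ has rank $9$. The image of $\wp_{t_j}$ contains the multiplicatively independent numbers $\wp_{t_j}(3e_i-H)=u_i^3$, for $i\le8$. So the kernel has rank at most one. It contains the primitive vector $\beta$, and hence
$$\ker\wp_{t_j}=\mathbb Z\beta. \tag{7.1}$$

**A smooth rational curve of class $\beta$.** Suppose $H^0(\Sigma,\beta)=0$. Then $H^0(\beta-\delta)=0$. Also $H^2(\beta-\delta)=H^0(-\beta)^*=0$, because $H\cdot\beta>0$. Riemann–Roch gives $\chi(\beta-\delta)=0$, so $H^1(\beta-\delta)=0$. The nonzero section of the trivial bundle $\mathcal O(\beta)|_D$ then lifts to $\Sigma$, a contradiction.

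So there is an effective divisor $C$ of class $\beta$. Since $C\cdot D=D^2=0$, every component of $C$ other than $D$ is disjoint from $D$. By (7.1), the class of such a component is a multiple of $\beta$, and the multiple is positive because $\beta$ is effective. As $\beta$ and $\delta$ are linearly independent, $C$ is integral and disjoint from $D$. By adjunction it is a smooth rational $(-2)$-curve.

**Its normal bundle.** Consider the sequence
$$0\to\mathcal O_C(-2)\to N_{C/Y}\to\mathcal O_C\to0.$$
If it split, $C$ would lift to a relative Cartier divisor $C_\varepsilon$ in the fibre $\Sigma_\varepsilon$ over $t=t_j+\varepsilon$, where $\varepsilon^2=0$. Since $H^1(\mathcal O_\Sigma)=0$, the line bundle $\mathcal O(C_\varepsilon)$ would be $\mathcal O(e_1-e_2+j\delta)$ on $\Sigma_\varepsilon$. It would be trivial on $D\times\operatorname{Spec}\mathbb C[\varepsilon]$, which is disjoint from $C_\varepsilon$. But its class in $\mathbb G_m(\mathbb C[\varepsilon])$ is
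$$\tfrac23\big(u(t_j+\varepsilon)\big)^{-j}=1-j\varepsilon/t_j\ne1.$$
So the sequence does not split, and $N_{C/Y}\cong\mathcal O(-1)^{\oplus2}$.

**The collection.** The sheaf $\mathcal O_C$ is therefore spherical, and its twist $T$ is an autoequivalence of $D^b(Y_{\mathbb C})$ [ST]. Hence $T(\mathcal O_Y)$ belongs to a full exceptional collection. Serre duality gives $\operatorname{RHom}(\mathcal O_C,\mathcal O_Y)=\mathbb C[-3]$, so
$$T(\mathcal O_Y)=\operatorname{Cone}(\mathcal O_C[-3]\to\mathcal O_Y),\qquad \mathcal H^2(T(\mathcal O_Y))=\mathcal O_C .$$
An automorphism of $\mathbb C$ that fixes $T(\mathcal O_Y)$ must fix $C$, and so must fix its image $t_j\in\mathbb P^1$. Thus $T(\mathcal O_Y)$ has at least $j$ conjugates. ∎

## 8. Proofs of the main theorems

*Proof of Theorem B.* Theorems 4.1 and 5.1 give (1)⇒(2), and (2)⇒(3) is clear. In (3), the variety $X$ is defined over $\overline{\mathbb Q}$. By Lemma 2.2, so is the image of a full exceptional collection of $\mathcal T$. The category generated by the descended collection is a model of $\mathcal T$ over $\overline{\mathbb Q}$. ∎

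*Proof of Theorem A.* Krah [Kr, Thm. 1.1] proved that the blow-up $S'$ of $\mathbb P^2$ in ten general points has a non-full exceptional collection of $13=\operatorname{rk}K_0(S')$ line bundles $L_1,\dots,L_{13}$. Its orthogonal $\mathcal P$ is a phantom. The condition on the points in his proof is the vanishing of $H^0$ for finitely many line bundles. This is a nonempty Zariski open condition, so we may choose the ten points to be rational. Then $S'$ has a full exceptional collection over $\mathbb Q$ by [Or1].

Let $Y$ be the threefold of Proposition 7.1. By Theorem 3.1, choose $m$ such that $D^b(S')$ and $D^b(Y)$ both have complemented embeddings in $D(2^{[m]})$ over $\mathbb Q$. Let $X$ have size $m$. By Theorem 5.1, both categories embed in $D^b(X)$ over $\mathbb Q$. In cases (a)–(c), these embeddings are complemented over $\mathbb C$.

(1) The image of $\mathcal P$ is admissible in $D^b(X)$, so it is a phantom on $X$.

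(2) There is a decomposition
$$D^b(X)=\langle\mathcal P,L_1,\dots,L_{13},F_1,\dots,F_s\rangle$$
with the $F_i$ exceptional. Hence $\operatorname{rk}K_0(X)=13+s$, and the displayed exceptional objects do not generate.

(3) For a full exceptional collection $\mathbb E$ on $X$, let $\deg\mathbb E$ be the number of its conjugates, counted up to termwise isomorphism. By Lemma 2.2, $\mathbb E$ is defined over a number field, so $\deg\mathbb E$ is finite.

The embedding of $D^b(Y)$ is defined over $\mathbb Q$, so it commutes with conjugation. It is injective on isomorphism classes. Embed the collections of Proposition 7.1 and extend them to full exceptional collections on $X$. This shows that $\deg$ is unbounded.

Mutations, shifts and twists by line bundles are invertible operations that commute with conjugation; here we use that all line bundles on $X$ are defined over $\mathbb Q$. So they preserve $\deg$. The group $\operatorname{Aut}^0(X)$ fixes every exceptional collection, by Lemma 2.2. Hence these operations together have infinitely many orbits.

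Since $X$ is Fano, $\operatorname{Aut}D^b(X)=\mathbb Z\times(\operatorname{Pic}X\rtimes\operatorname{Aut}X)$ by [BO], and $\operatorname{Aut}X$ is a linear algebraic group. So shifts, line bundles and $\operatorname{Aut}^0(X)$ generate a subgroup of finite index. Autoequivalences commute with mutations and termwise shifts. Each orbit in (3) is therefore a finite union of the orbits just considered, and there are still infinitely many. ∎

**Corollary 8.1.** *The moduli space $\overline M_{0,n}$ contains a phantom for all large $n$.*

*Proof.* For $n\geq 2m+3$ there are morphisms
$$\overline M_{0,n}\to\overline M_{0,2m+3}\to(\overline M_{0,5})^m\to(\mathbb F_1)^m.$$
The first forgets markings. The $i$-th component of the second keeps the markings $1,2,3,2i+2,2i+3$. The third contracts three exceptional curves on each factor. The second and third maps are birational. All three satisfy $Rf_*\mathcal O=\mathcal O$, so pullback is fully faithful. Apply Theorem A(1). ∎

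## 9. Ordinary Grassmannians contain no cube

The analogue of Theorem B(2) is false for Grassmannians of type A. The argument is Polishchuk's localisation at roots of unity [Po].

**Proposition 9.1.** *If $(E,F)$ is an exceptional pair on $X=\operatorname{Gr}(k,n)$, then $\operatorname{Ext}^\bullet(E,F)$ is not one-dimensional.*

*Proof.* Exceptional objects lift to the $SL_n$-equivariant derived category [Po, §2]. Let $g\in SL_n$ be diagonal, with eigenvalues the $n$ roots of $z^n=(-1)^{n-1}$. It has finite order and isolated fixed points. At each fixed point $p$ we have $\det(g\mid T_p)=(-1)^{k(n-1)}$.

Let $e_p$ and $f_p$ be the supertraces of $g$ on the derived fibres of $E$ and $F$. The Lefschetz formula gives
$$\tau(E,F):=\sum_i(-1)^i\operatorname{tr}\big(g\mid\operatorname{Ext}^i(E,F)\big)=\sum_p\frac{\overline{e_p}\,f_p}{\det(1-g\mid T_p^*)} .$$
Complex conjugation multiplies each denominator by $(-1)^{\dim X}\det(g\mid T_p)$, a sign independent of $p$. Hence $\tau(E,F)=\pm\overline{\tau(F,E)}=0$. The trace of $g$ on a one-dimensional representation cannot vanish. ∎
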